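\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\title{Cyclicity of a periodic orbit of a polynomial vector field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{mytheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newenvironment{theorem-proof}[1]
{\par\medskip\noindent\underline{Proof of #1}\par\nobreak\noindent}
{\hfill$\Box$\par\medskip}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\maketitle

\begin{abstract}
  We show that the number of limit cycles which can be born from one
  periodic orbit of a planar vector field of degree $n$, under
  perturbations of degree $n$, grows faster than every power of $n$.
  The proof uses an identity between modular functions to construct
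  Melnikov functions with a zero of very high multiplicity.
\end{abstract}

\section{Introduction}

Smale's version of Hilbert's 16th problem \cite{smale} asks whether the
maximal number $H(n)$ of limit cycles of a planar vector field of degree
$n$ is bounded by a power of $n$. The question has local versions, in
which one counts only the cycles born from a given invariant set, see
\cite{roussarie}. The simplest such set is a periodic orbit. Its return
map is analytic in the point and in the coefficients of the field, and
its cyclicity is finite by a theorem of Fran\c{c}oise and Pugh
\cite{fp}. We will study how this cyclicity grows with $n$.

The global problem has changed a great deal recently. The lower bound of
order $n^2\log n$ of Christopher and Lloyd \cite{cl} was raised to
$n^{2.22}$ in \cite{lqs} and to $n^4$ by Lundberg \cite{lundberg}. A
preprint of Gerko \cite{gerko}, which I know only through its citation
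in \cite{frijio}, announces superpolynomially many limit cycles. For
periodic orbits and for elementary foci, on the other hand, all lower
bounds known to me are of order $n^2$, which is the order of the number
of coefficients of the field, see \cite{otrokov}, \cite{ilyashenko},
\cite{lt}.

Global examples do not give local ones. One can squeeze a nest of limit
cycles onto a circle, but the limiting field then usually vanishes on
the circle. If $m$ cycles collapse onto a true periodic orbit, the
normalised displacement functions converge to a non zero analytic
function with a zero of multiplicity at least $m$. So about $m$ exact
equations have to hold, and there are only about $n^2$ unknowns.

We will see that this can nevertheless happen with $m$ larger than any
fixed power of $n$. The exact equations come from the function
$\Delta(Nz)/\Delta(z)$, where $\Delta$ is the modular discriminant. It
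has a zero of order $N-1$ at one cusp and explicit expansions at all the
others. We combine this with the separation identity and the graph
reduction which Frijio \cite{frijio} used to disprove the
$\tau$-conjecture for Newton polygons. This gives a short sum of
products of algebraic functions with a zero of high multiplicity. We
then realise this sum exactly as a Melnikov function of a real vector
field.

The periodic orbit in our examples lies in an annulus of periodic
orbits. The method gives no new bound for the multiplicity of an
isolated limit cycle, or for the cyclicity of an elementary centre or
focus.

\section{Statements of results}

Throughout the paper $r\ge2$ is a fixed power of $2$. The constants in
$O(\cdot)$ and the meaning of ``large'' may depend on $r$.

\subsection{Periodic orbits}

A periodic orbit is a closed trajectory which is not a singular point.
It need not be isolated.

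\begin{definition}
  Let $\gamma$ be a periodic orbit of a real planar vector field $X_0$
  of degree at most $n$. We say that $\gamma$ has \emph{cyclicity} at
  least $m$ in degree $n$ if for every neighbourhood $U$ of $\gamma$
  there are fields of degree at most $n$, with coefficients arbitrarily
  close to those of $X_0$, which have at least $m$ limit cycles in $U$.
  The supremum of these $m$ over all $X_0$ and $\gamma$ is denoted by
  $C(n)$.
\end{definition}

\begin{mytheorem}\label{thr:main}
  For every $A>0$ one has $C(n)\ge n^A$ for all sufficiently large $n$.

  This cyclicity is attained by the unit circle, regarded as a periodic
  orbit of a field $X_0=Q(x,y)(-y\partial_x+x\partial_y)$, where the
  polynomial $Q$ is positive on the circle.
\end{mytheorem}

Thus the polynomial bound in Smale's question fails already in an
arbitrarily small neighbourhood of one periodic orbit.

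\subsection{Melnikov functions}

For a generic polynomial Hamiltonian the multiplicity of a zero of an
Abelian integral is bounded by a power of the degree \cite{mardesic}.
The next theorem shows that no such bound holds for Melnikov functions
of higher order of perturbations of the fields $X_0$ above. We use
$h=x^2+y^2-1$ as a coordinate on a transversal.

\begin{mytheorem}\label{thr:melnikov}
  There is $c=c(r)>0$ such that for all large $n$ there is a family
  $X_0+\epsilon X_1+\epsilon^rX_2$ of fields of degree at most $n$, with
  $X_0$ of the form above, whose return map near the unit circle is
  $$
  h\mapsto h+\epsilon^{2r-1}M(h)+O(\epsilon^{2r}),
  $$
  where $M\not\equiv0$ has a zero of multiplicity at least
  $cn^{r/30000}$ at $h=0$.
\end{mytheorem}

Here and below, remainders in $\epsilon$ refer to a fixed family. We
make no attempt to optimise the numerical constants.

\subsection{Sums of products of algebraic functions}

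A holomorphic germ $u(h)$ at $0\in\C$ is \emph{algebraic of degree at
most $s$} if $P(h,u(h))=0$ for a non zero polynomial $P$ of total degree
at most $s$. Both previous theorems follow from the next one.

\begin{mytheorem}\label{thr:algebraic}
  For all large $s$ there are holomorphic germs $u_{ij}$, algebraic of
  degree at most $s$, such that
  \begin{equation}\label{eq:F}
    F(h)=\sum_{i=1}^{s}\prod_{j=1}^{r}u_{ij}(h)
  \end{equation}
  is not identically zero and has a zero of multiplicity at least
  $s^{r/5000}$ at $h=0$.
\end{mytheorem}

For sums of square roots of polynomials, without products, the
multiplicity is polynomially bounded \cite{ks}. The analogous question
for non zero roots of sums of products of sparse polynomials is
discussed in \cite{hrubes}; Theorem~\ref{thr:algebraic} does not answer
it. The polynomials constructed in \cite{frijio} have many roots, but
these roots are simple and far apart.

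\section{Splitting functions of many variables}
\label{sec:split}

Set $K=r^{r^2}$. Suppose that finitely many variables with finite ranges
are divided into groups numbered $1,\ldots,K$. We call a function of
these variables \emph{split} if there is a partition of $\{1,\ldots,K\}$
into $r$ blocks of size $K/r$ such that the function is a product of $r$
factors, one for each block, depending only on the groups in that block.
Different split functions may use different partitions. A split function
stays split if we multiply it by a function of one group, or sum it over
one of the variables.

The first two statements of this section are taken from \cite{frijio}.
The lemma is Lemma~3.1 there, and the proposition is what the argument
of Sections~4 and~5 there gives for a fixed graph. We include the proofs
because everything else depends on them. Let $\cP(e)$ be the set of
partitions of the integer $e\ge0$. We will use the classical estimate
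$|\cP(e)|\le\exp(3\sqrt e)$.

\begin{lemma}[\cite{frijio}]\label{lm:sep}
  Let $L=e_0+e_1$. For $a,c\in\cP(e_0)$ and $b,d\in\cP(e_1)$ one has
  $\one_{a=c}\one_{b=d}=\sum_{m=0}^{2L}F_m(a,b,c,d)$, where each $F_m$
  is a sum of at most $(2L+1)^2$ functions of the form
  $$
  \sum_{\pi\in\cP(m)}U(\pi,a,b)V(\pi,c,d),
  $$
  and is also a sum of at most $(2L+1)^2$ functions of the form
  $$
  \sum_{\pi\in\cP(2L-m)}U(\pi,a,d)V(\pi,c,b).
  $$
\end{lemma}

\begin{proof}
  Let $B_{pq}(t)$ be the coefficient of $x^{q-1}$ in
  $p(1-t)(1-x)^{p-1}(1-tx)^{-p-1}$. It is a polynomial of degree at most
  $q$ which vanishes at $t=1$. Comparing coefficients in
  $$
  (1-t)^2\sum_{l\ge1}
  \frac{l\,t^l((1-x)(1-y))^{l-1}}{((1-tx)(1-ty))^{l+1}}
  =\frac t{(1-txy)^2}
  $$
  we get
  \begin{equation}\label{eq:orth}
    \sum_{l\ge1}\frac{t^l}{l}B_{lp}(t)B_{lq}(t)=p\,t^p\one_{p=q}.
  \end{equation}

  Regard the parts of $a,b,c,d$ as distinct objects and give weights to
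  pairs of parts. Two parts of the same partition have weight $0$. For
  a part of size $p$ of the first named partition and a part of size $q$
  of the second, the weight is
  $$
  \begin{array}{ll}
    p\,t^p\one_{p=q}&\mbox{for }(a,c)\mbox{ and }(b,d),\\
    t^pB_{pq}(t)&\mbox{for }(a,d)\mbox{ and }(c,b),\\
    t^qB_{pq}(1/t)&\mbox{for }(a,b)\mbox{ and }(c,d).
  \end{array}
  $$
  Let $G(t)$ be the sum, over all perfect matchings of the parts, of the
  products of the weights. Then $\deg G\le2L$ and
  $G(1)=\kappa(a)\kappa(b)\one_{a=c}\one_{b=d}$ for a positive function
  $\kappa$. Define $F_m$ as the coefficient of $t^m$ in
  $G/(\kappa(a)\kappa(b))$.

  To a part of size $p$ of $a$ or $c$ attach the sequence
  $f_l=l\one_{l=p}$, and to a part of size $q$ of $b$ or $d$ the
  sequence $f_l=B_{lq}(t)$. By (\ref{eq:orth}), a pair which joins
  $\{a,b\}$ to $\{c,d\}$ has weight $\sum_l(t^l/l)f_l\tilde f_l$, where
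  $f$ and $\tilde f$ are the sequences of its two members. Expand these
  sums and collect the terms according to the partition $\sigma$ formed
  by the indices $l$. This gives
  $$
  G=\sum_\sigma t^{|\sigma|}\,G_\sigma(a,b;t)\,\tilde G_\sigma(c,d;t),
  $$
  where $G_\sigma$ and $\tilde G_\sigma$ are polynomials in $t$. In the
  coefficient of $t^m$ fix $|\sigma|\le m$ and the power of $t$ taken
  from $G_\sigma$. There are at most $(m+1)^2$ choices, and
  $\cP(|\sigma|)$ embeds in $\cP(m)$. This is the first decomposition.
  Exchanging $b$ and $d$ replaces $G(t)$ by $t^{2L}G(1/t)$, which gives
  the second.
\end{proof}

Consider the graph with vertices $1,\ldots,K$ and two edges $i\to j$ for
every ordered pair $(i,j)$, including $i=j$. Put a variable with $D$
possible values at each end of each edge, and group the variables by
vertices. Let $I$ be the indicator of the condition that the two ends of
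every edge agree.

\begin{proposition}[\cite{frijio}]\label{pr:graph}
  For large $D$ the function $I$ is a sum of at most $D^{9K^2/r}$ split
  functions.
\end{proposition}

\begin{proof}
  Say that an edge has weight $e$ if its variables range over $\cP(e)$.
  Let $\lambda=\lceil\log_2D\rceil$. Padding subsets of
  $\{2,\ldots,\lambda+1\}$ with ones shows that
  $|\cP((\lambda+1)^2)|\ge D$. So we can assume that all weights equal
  $(\lambda+1)^2$. Their sum is $E=2K^2(\lambda+1)^2$.

  Take any weighted graph whose vertices form a $g\times g$ array, with
  $g$ even, which has an even number $\nu$ of edges for each ordered
  pair of vertices and total weight at most $E$. Divide the edges into
  couples of the form
  $$
  (i,j)\to(i',j'),\qquad (i,j')\to(i',j).
  $$
  For this, take the first member from the first half of its bundle of
  parallel edges and the second member from the second half. Let $a,c$
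  be the variables of the first edge and $b,d$ those of the second. Then
  $a,b$ lie in row $i$ and $c,d$ in row $i'$, while $a,d$ lie in column
  $j$ and $c,b$ in column $j'$.

  Apply Lemma~\ref{lm:sep} to every couple and fix the indices $m$. The
  sums $\sum m$ and $\sum(2L-m)$ over the couples add up to at most
  $2E$. If the first is at most $E$, use the first decomposition for all
  couples and merge each row into one vertex. Otherwise use the second
  decomposition and merge the columns. Each couple becomes one new edge
  carrying $\pi$, and the factors $U,V$ belong to its two end vertices.

  So the old indicator is a sum of $E^{O(1)}$ terms. Each term is
  obtained by multiplying the indicator of a new graph by one factor for
  each new vertex, depending on the old and new variables at that
  vertex, and summing over the new variables. The new graph has $g$
  vertices, half as many edges, and total weight at most $E$. It has an
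  even number $\nu g^2/2$ of edges for each ordered pair.

  Repeat this step $2\log_2r$ times. We get $E^{O(1)}$ graphs with $r$
  vertices, each made of $K/r$ original vertices, and with $2K^2/r^2$
  edges. Fixing a value on every edge of such a graph leaves a split
  function. By the Cauchy--Schwarz inequality the number of ways to do
  this is at most
  $$
  \exp\Bigl(3\sqrt{2K^2E/r^2}\Bigr)=\exp\bigl(6K^2(\lambda+1)/r\bigr).
  $$
  It remains to notice that $6/\ln2<9$.
\end{proof}

We will use the proposition in the following form.

\begin{lemma}\label{lm:linear}
  Let $Y$ be large. For $1\le u,i\le K$ let $A_{ui}$ be integer
  $26\times26$ matrices with entries bounded by $(\log Y)^K$ in absolute
  value, and let $g_u:\Z^{26}\to\C$ be arbitrary functions. Let the
  $i$th group of variables be a vector $\xi_i\in\Z^{26}$ with
  $\|\xi_i\|_\infty\le Y^3$. Then
  $$
  \prod_{u=1}^Kg_u\Bigl(\sum_{i=1}^KA_{ui}\xi_i\Bigr)
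  $$
  is a sum of at most $Y^{1170K/r}$ split functions.
\end{lemma}

\begin{proof}
  Let $Z=\lceil Y^{4/K}\rceil$. Write
  $\xi_i=\sum_{v=1}^KZ^{v-1}\xi_{iv}$, using for each coordinate the
  base $Z$ digits of its absolute value together with its sign. Put
  $\eta_{uv}=\sum_iA_{ui}\xi_{iv}$. All vectors $\xi_{iv}$ and
  $\eta_{uv}$ lie in a fixed set of $D=\lfloor Y^{130/K}\rfloor$
  elements, and the argument of $g_u$ is $\sum_vZ^{v-1}\eta_{uv}$.

  In our graph let the first edge $i\to v$ carry $\xi_{iv}$ and the
  second edge $v\to u$ carry $\eta_{uv}$. Attach three factors to the
  vertex $v$. The first checks that the outgoing first edges carry the
  digits of $\xi_v$. The second checks that the outgoing second edges
  carry the required linear combinations of the incoming first edges.
  The third is $g_v$, evaluated using the incoming second edges. These
  factors depend only on $\xi_v$ and on the edge variables at $v$. Our
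  function is the sum, over all edge variables, of $I$ times all these
  factors. Now apply Proposition~\ref{pr:graph}.
\end{proof}

\section{Zeros of high multiplicity}
\label{sec:modular}

Let $k=K/4$, so $k\ge4$. For a large $s$ define $B$ by
$(2B)^{1200K/r}=s$. By the prime number theorem the interval $[B,2B]$
contains $k$ distinct primes
$$
p_i=Y+\alpha_i,\qquad 0\le\alpha_i=O(\log Y),
$$
where $Y=p_1$. Put $N=p_1\cdots p_k$.

For $z$ in the upper half plane let $q=e^{2\pi iz}$. We will use Euler's
formula
$$
\Delta(z)=\sum_{m\ge1}\tau(m)q^m
=\Bigl(\sum_{n\ge0}\chi(n)q^{n^2/24}\Bigr)^{24},
$$
where $\chi$ is the primitive real character modulo $12$. We set
$\tau(m)=0$ if $m$ is not a positive integer.

\begin{lemma}\label{lm:tau}
  Let $a$ divide $N$ and let $0\le e\le3kY$ be an integer. For
  $1\le i\le k$ let the $i$th group consist of one integer variable
  $l_i$, $|l_i|\le Y^3$, and let the other groups be empty. Then
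  $$
  T_{a,e}(l)=\tau\Bigl(-\frac N{a^2}\Bigl(e+\sum_{i=1}^k\frac{l_i}{p_i}
  \Bigr)\Bigr)
  $$
  is a sum of $O(Y^{1170K/r})$ split functions.
\end{lemma}

\begin{proof}
  Introduce the polynomials
  $$
  a(X)=\prod_{p_i|a}(X+\alpha_i),\qquad
  \Lambda(X)=-e\prod_i(X+\alpha_i)-\sum_il_i\prod_{i'\ne i}(X+\alpha_{i'}).
  $$
  By Euler's formula $T_{a,e}(l)$ is the sum of
  $\chi(n_1)\cdots\chi(n_{24})$ over the non negative solutions of
  $$
  a^2(n_1^2+\cdots+n_{24}^2)=24\Lambda(Y).
  $$
  Since $\Lambda(Y)=O(Y^{k+2})$, all $n_\nu$ are less than $Y^k$. Write
  $n_\nu=n_\nu(Y)$, where $n_\nu(X)$ is the unique polynomial of degree
  less than $k$ with coefficients in $\{0,\ldots,Y-1\}$. The equation
  says that
  $$
  S(X)=a(X)^2\sum_\nu n_\nu(X)^2-24\Lambda(X)
  $$
  vanishes at $Y$. This polynomial has degree at most $K-2$ and integer
  coefficients bounded by $Y^{3+o(1)}$.

  If $S(Y)=0$, then $S=(X-Y)E$ for a unique integer polynomial $E$. Its
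  coefficients satisfy $E_i=(E_{i-1}-S_i)/Y$, so they are bounded by
  $Y^3$. Two polynomials of degree less than $K$ are equal when they
  agree at $1,\ldots,K$. Therefore
  \begin{equation}\label{eq:test}
    \one_{S(Y)=0}=\sum_E\prod_{u=1}^K\one_{S(u)=(u-Y)E(u)},
  \end{equation}
  where $E$ runs over the integer polynomials of degree at most $K-2$
  with coefficients bounded by $Y^3$.

  Let $\xi_i\in\Z^{26}$ consist of $l_i$ and of the coefficients of
  $X^{i-1}$ in $n_1,\ldots,n_{24},E$, missing entries being zero. The
  $u$th factor in (\ref{eq:test}) is a function of
  $$
  (\Lambda(u),n_1(u),\ldots,n_{24}(u),E(u)).
  $$
  Up to a constant vector this is $\sum_iA_{ui}\xi_i$, where the
  $A_{ui}$ are diagonal integer matrices with entries $O((\log Y)^k)$.
  So Lemma~\ref{lm:linear} applies to the product in (\ref{eq:test}).

  The factor $\prod_\nu\chi(n_\nu(Y))$ is constant once the coefficients
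  of all $n_\nu$ are fixed modulo $12$. There are $O(1)$ ways to fix
  them, and each restricts the vectors $\xi_i$ separately. Summation
  over the coefficients of $n_\nu$ and $E$ keeps the functions split.
\end{proof}

We need some classical facts, see \cite{lang}. A holomorphic
$SL_2(\Z)$-invariant function with a pole of order at most $m$ in $q$ is
a polynomial of degree at most $m$ in $j=q^{-1}+744+\cdots$. In
particular, for $e\ge0$ there is a polynomial $J_e$ of degree $e$ with
$J_e(j)=q^{-e}+O(q)$.

The function $w_i(z)=j(p_iz)$ has stabiliser $\Gamma_0(p_i)$ in
$SL_2(\Z)$. Its $p_i+1$ conjugates $w_i\circ\gamma$ are $j(p_iz)$ and
$j((z+b)/p_i)$, $0\le b<p_i$.

The function $f(z)=\Delta(Nz)/\Delta(z)$ is invariant under
$\Gamma_0(N)=\bigcap_i\Gamma_0(p_i)$. The cosets $\Gamma_0(N)\gamma$
correspond to the triples $(a,b,d)$ with $ad=N$ and $b\in\Z/d\Z$, and
$$
f(\gamma z)=d^{-12}\,\Delta\Bigl(\frac{az+b}d\Bigr)\Big/\Delta(z).
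$$
The shift $z\mapsto z+1$ replaces $b$ by $b+a$. Since $N$ is square
free, it permutes the $d$ cosets with a given $d$ cyclically.

\begin{theorem-proof}{Theorem~\ref{thr:algebraic}}
  Let $\Psi_{i,\gamma}(W;z)=\prod(W-w(z))$, where $w$ runs over the
  conjugates of $w_i$ other than $w_i\circ\gamma$. Consider the Lagrange
  interpolation polynomial
  $$
  G(W_1,\ldots,W_k;z)=\sum_{\gamma\in\Gamma_0(N)\backslash SL_2(\Z)}
  f(\gamma z)\prod_{i=1}^k\Psi_{i,\gamma}(W_i;z).
  $$
  If we put $W_i=w_i(z)$, only the trivial coset contributes. Hence
  \begin{equation}\label{eq:order}
    G(w_1(z),\ldots,w_k(z);z)=q^{N-1-\sum p_i^2}(1+O(q)).
  \end{equation}

  Now we compute $G$ in another way. The action of $SL_2(\Z)$ on $z$
  permutes the summands. The coefficients of $\Psi_{i,\gamma}$ are
  Laurent series in $q^{1/p_i}$ with exponents at least $-p_i-1$, and
  the exponents of $f\circ\gamma$ are greater than $-1$. So $G$ is a
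  polynomial in $j$ of degree at most $3kY$, and
  $$
  G=\sum_{e=0}^{3kY}J_e(j)\,G_e(W_1,\ldots,W_k),
  $$
  where $G_e$ is the coefficient of $q^{-e}$ in $G$.

  For $d|N$ take the coset $\gamma$ with triple $(N/d,0,d)$. Expand
  $\Psi_{i,\gamma}$ as $\sum_lP_{d,i,l}(W_i)q^{l/p_i}$, including the
  factor $1/\Delta(z)$ in the series with $i=1$. The sum over the $d$
  cosets with this $d$ keeps the integer powers of $q$ and multiplies
  them by $d$. It follows that
  $$
  G_e=\sum_{d|N}d^{-11}\sum_{l_1,\ldots,l_k}T_{N/d,e}(l)
  \prod_{i=1}^kP_{d,i,l_i}(W_i).
  $$
  In a non zero term we have $l_i/p_i\ge-p_i-2$ and $\sum l_i/p_i<0$.
  So the sum can be restricted to $|l_i|\le Y^3$.

  Apply Lemma~\ref{lm:tau}, sum over $l$, and put $J_e(j)$ into one of
  the factors. We see that $G$ is a sum of
  $O(Y^{1+1170K/r})$ products of $r$ polynomials, and this number is at
  most $s$. Each of these polynomials $R$ has degree at most $3kY$ in
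  $j$. It involves at most $K/r$ of the variables $W_i$ and has degree
  at most $p_i$ in $W_i$.

  Take $h=1/j$ as a local coordinate at $q=0$ and let $L=Y^3$. Replace
  each variable $W_i$ which occurs in $R$ by a conjugate of $w_i$. There
  are $\nu\le(2Y)^{K/r}$ ways to do this, and every resulting function
  is $O(|q|^{-L})$ as $q\to0$. The $m$th elementary symmetric function
  of these $\nu$ functions is invariant, so it is a polynomial in $j$ of
  degree at most $mL$. Hence $u=h^LR(j,w_1,\ldots,w_k)$ is algebraic in
  $h$ of degree at most $L\nu\le s$. It is holomorphic at $h=0$ because
  $j$ and the $w_i$ are Laurent series in $q$ itself.

  Thus $F=h^{rL}G(w_1,\ldots,w_k;z)$ has the form (\ref{eq:F}). By
  (\ref{eq:order}) it is not identically zero, and its order at $0$ is
  at least $N\ge B^{K/4}\ge s^{r/5000}$.
\end{theorem-proof}

\section{Periods and iterated integrals}
\label{sec:periods}

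From now on $F$ is the function given by Theorem~\ref{thr:algebraic}. In
this section we write it as an iterated integral of rational forms. The
first step is the familiar representation of an algebraic function as a
residue, compare \cite{furstenberg}.

\begin{lemma}\label{lm:residue}
  Let $u$ be a holomorphic germ, algebraic of degree at most $s$. There
  is a rational function $R(z,h)$, with numerator and denominator of
  degree $O(s^3)$, such that the denominator equals $z$ when $h=0$, and
  $\oint R(z,h)\,dz=u(h)$ for small $h$. The integral is taken over any
  fixed circle centred at $0$.
\end{lemma}

\begin{proof}
  Let $P(h,z)$ be the irreducible polynomial of $u$ and let $e$ be the
  order of $P_z(h,u(h))$ at $0$. By B\'ezout's theorem $e\le s^2$. Write
  $u=T+h^{e+1}\tilde u$, where $T$ is a polynomial of degree at most
  $e+1$ and $\tilde u(0)=0$. Taylor's formula at $z=u(h)$ shows that
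  $$
  \tilde P(h,z)=h^{-2e-1}P(h,T+h^{e+1}z)
  $$
  is a polynomial with $\tilde P(0,z)=cz$, $c\ne0$. For small $h$ its
  only root inside the circle is $\tilde u(h)$. Take
  $R=(T+h^{e+1}z)\tilde P_z/(2\pi i\tilde P)$.
\end{proof}

For functions of $h$ put $[u,v]=uv'-u'v$ and
$$
[v_1,\ldots,v_r]=[v_1,[v_2,\ldots[v_{r-1},v_r]\ldots]].
$$
We have $2uv=[u,hv]-[hu,v]$. By induction a product $u_1\cdots u_r$ is a
sum of $2^{r-1}$ brackets $[v_1,\ldots,v_r]$ in which $v_j$ is a
constant times $h^{e_j}u_j$, $0\le e_j<r$. Hence
\begin{equation}\label{eq:brackets}
  F=\sum_{i=1}^{S}[v_{i1},\ldots,v_{ir}],\qquad S=O(s),
\end{equation}
and each $v_{ij}$ is the integral of a rational function $R_{ij}$ with
the properties listed in Lemma~\ref{lm:residue}.

Let $\omega(z,h)$ and $\eta(z,h)$ be holomorphic for $z$ in a domain
$\Omega\subset\C$ and $h$ near $0$. For a loop $\gamma$ in $\Omega$ put
$$
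J(\gamma)=\int_{z_1<\cdots<z_r}
[\omega(z_1,\cdot),\ldots,\omega(z_{r-1},\cdot),\eta(z_r,\cdot)]
\,dz_1\cdots dz_r,
$$
where the points are ordered along $\gamma$. This is a linear
combination of iterated integrals of length $r$ of the $h$-derivatives
of $\omega\,dz$ and $\eta\,dz$.

We use the following properties of iterated integrals of holomorphic
forms \cite{chen}. Let $\pi^{(r)}$ be the $r$th term of the lower
central series of $\pi^{(1)}=\pi_1(\Omega)$. On $\pi^{(r)}$ the iterated
integrals of length $1,\ldots,r-1$ vanish, and those of length $r$ are
additive and invariant under free homotopy. To integrate
$\sigma_1\cdots\sigma_r$ over a nested commutator
$(\beta_1,(\beta_2,\ldots(\beta_{r-1},\beta_r)\ldots))$, one expands the
corresponding Lie bracket in non commuting symbols and replaces each
word $\beta_{i_1}\cdots\beta_{i_r}$ by
$\prod_l\oint_{\beta_{i_l}}\sigma_l$. The relation of such integrals and
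brackets to Melnikov functions is well known, see \cite{gavrilov},
\cite{mnop}.

The symmetries in the next proposition are what will allow us to use
this complex construction in a real vector field. Let
$\zeta=e^{\pi i/r}$.

\begin{proposition}\label{pr:forms}
  There are a trigonometric polynomial $\phi(\theta)$ of degree $O(s^2)$
  and rational functions $\omega(z,h)$, $\eta(z,h)$ of degree $O(s^4)$,
  whose coefficients depend continuously on a real parameter $\delta$,
  with the following properties.
  \begin{enumerate}
  \item For $h=\delta=0$ the denominators of $\omega$ and $\eta$ do not
    vanish on the closure of a bounded domain $\Omega$ which contains
    the loop $\phi$.
  \item $\phi(\theta+\pi/r)=\zeta\phi(\theta)$ and
    $\phi(-\theta)=\overline{\phi(\theta)}$.
  \item $\omega(\zeta z,h)=\omega(z,h)$,
    $\omega(\bar z,\bar h)=\overline{\omega(z,h)}$ and
    $\eta(\zeta z,h)=-\eta(z,h)$.
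  \item The loop $\phi$ belongs to $\pi^{(r)}$, and
    $J(\phi)=2rF(h+i\delta)$ for small $h$ and $\delta$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Denote the points $\nu e^{\pi i/4r}$, $\nu=1,\ldots,rS$, by $c_{lj}$,
  where $l\le S$ and $j\le r$. Put
  $$
  \omega_0=\sum_l\sum_{j<r}R_{lj}(z-c_{lj},h+i\delta),\qquad
  \eta_0=\sum_lR_{lr}(z-c_{lr},h+i\delta),
  $$
  and $\omega_1(z,h)=\omega_0(z,h)+\overline{\omega_0(\bar z,\bar h)}$.
  The functions
  $$
  \omega=\sum_{m=0}^{2r-1}\omega_1(\zeta^mz,h),\qquad
  \eta=\sum_{m=0}^{2r-1}(-1)^m\eta_0(\zeta^mz,h)
  $$
  have degree $O(s^4)$ and satisfy property 3.

  For $h=\delta=0$ their denominators vanish only at the points
  $\zeta^mc_{lj}$ and $\zeta^m\bar c_{lj}$. The distances between these
  points, and from them to $0$, are bounded below in terms of $r$. Let
  $\Omega$ be a large disk centred at $0$ from which we remove the disks
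  of a small radius $\kappa=\kappa(r)$ around these points. For small
  $h$ and $\delta$ the functions $\omega$ and $\eta$ are holomorphic in
  $\Omega$.

  Choose loops $\beta_{lj}$, based at $0$, which go once around $c_{lj}$
  and around no other hole. They can be taken of length $O(s)$ and at
  distance at least $\kappa$ from $\partial\Omega$. If $j<r$, the
  periods of $\omega\,dz$ and $\eta\,dz$ along $\beta_{lj}$ are
  $v_{lj}(h+i\delta)$ and $0$. If $j=r$, they are $0$ and
  $v_{lr}(h+i\delta)$.

  Let $\gamma$ be the product over $l$ of the nested commutators of
  $\beta_{l1},\ldots,\beta_{lr}$. It has length $O(s^2)$. In the
  expansion of the $l$th Lie bracket the only word ending with
  $\beta_{lr}$ is $\beta_{l1}\cdots\beta_{lr}$, and its coefficient is
  $1$. So (\ref{eq:brackets}) gives $J(\gamma)=F(h+i\delta)$. The
  rotation $z\mapsto\zeta z$ multiplies $\omega\,dz$ by $\zeta$ and
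  $\eta\,dz$ by $-\zeta=\zeta^{1-r}$. Hence
  $J(\zeta^m\gamma)=J(\gamma)$. On the other hand
  $J(\zeta^m\bar\gamma)=0$, because $\eta\,dz$ has zero periods along
  all the loops $\zeta^m\bar\beta_{lj}$.

  Parametrise $\gamma$ by $[0,\pi/2r]$ with constant speed, and extend
  it to a loop $\Gamma$ by the two rules of property 2. This loop is a
  product of the loops $\zeta^m\gamma$ and $(\zeta^m\bar\gamma)^{-1}$,
  $0\le m<2r$. It belongs to $\pi^{(r)}$, and
  $J(\Gamma)=2rF(h+i\delta)$. Its Lipschitz constant is $O(s^2)$, so by
  Jackson's theorem there is a trigonometric polynomial $\phi$ of degree
  $O(s^2)$ with $|\phi-\Gamma|<\kappa/2$. Averaging $\phi$ over the
  symmetries keeps this inequality and gives property 2. Finally, $\phi$
  is freely homotopic to $\Gamma$ in $\Omega$.
\end{proof}

\section{Perturbations of circular orbits}
\label{sec:circle}

With $\phi$, $\omega$, $\eta$ as in Proposition~\ref{pr:forms}, put
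$$
a(\theta,h)=\omega(\phi(\theta),h)\phi'(\theta),\qquad
b(\theta,h)=\eta(\phi(\theta),h)\phi'(\theta),
$$
and consider, for small real $h$ and $\delta$, the real equation
\begin{equation}\label{eq:ode}
  \frac{dh}{d\theta}=\epsilon(a+\bar a)+\epsilon^r(b+\bar b).
\end{equation}

\begin{proposition}\label{pr:return}
  The time $2\pi$ map of (\ref{eq:ode}) is
  $$
  h\mapsto h+4r\,\epsilon^{2r-1}\re F(h+i\delta)+O(\epsilon^{2r}).
  $$
\end{proposition}

\begin{proof}
  Let $A$ be either $a+\bar a$ or $a$. Let $g_\theta$ be the solution
  map of $dh/d\theta=\epsilon A$ from time $0$ to time $\theta$; in the
  second case it is complex. For a function $v(h)$ put
  $g_\theta^*v=(v\circ g_\theta)/g_\theta'$. Then
  \begin{equation}\label{eq:ad}
    \frac d{d\theta}\,g_\theta^*v=\epsilon\,g_\theta^*[A(\theta,\cdot),v].
  \end{equation}

  In both cases $g_{2\pi}^*v=v+O(\epsilon^r)$. Indeed, the reflection
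  symmetries give $a(-\theta,h)=-\overline{a(\theta,h)}$. So $a+\bar a$
  is odd in $\theta$, the solutions are even and therefore periodic, and
  in the first case $g_{2\pi}$ is exactly the identity. In the second
  case iterate (\ref{eq:ad}). The coefficient of $\epsilon^l$ in
  $g_{2\pi}^*v$ is a combination of iterated integrals of length $l$
  along $\phi$, and these vanish for $0<l<r$. The same expansion shows
  that
  \begin{equation}\label{eq:complex}
    \int_0^{2\pi}g_\theta^*b\,d\theta=\epsilon^{r-1}J(\phi)+O(\epsilon^r)
  \end{equation}
  when $A=a$. We claim that (\ref{eq:complex}) holds for $A=a+\bar a$ as
  well.

  By the rotational symmetries, the frequencies in the Fourier series of
  $a$, $\bar a$ and $b$ are congruent modulo $2r$ to $1$, $-1$ and $1-r$
  respectively. Define $b_0=b$ and $b_{l+1}=-[A,c_l]$, where $c_l$ is
  the periodic primitive of $b_l$ in $\theta$ with zero mean. The
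  frequencies of $b_l$ are congruent to numbers between $1-r-l$ and
  $1-r+l$. For $l\le r-2$ none of these numbers is divisible by $2r$, so
  $b_l$ has zero mean and the definition makes sense. Integration by
  parts and (\ref{eq:ad}) give
  $$
  \int_0^{2\pi}g_\theta^*b_l\,d\theta
  =g_{2\pi}^*c_l(0,\cdot)-c_l(0,\cdot)
  +\epsilon\int_0^{2\pi}g_\theta^*b_{l+1}\,d\theta .
  $$
  The boundary term is $O(\epsilon^r)$. Hence, for both choices of $A$,
  $$
  \int_0^{2\pi}g_\theta^*b\,d\theta
  =\epsilon^{r-1}\int_0^{2\pi}b_{r-1}\,d\theta+O(\epsilon^r).
  $$
  A term of $b_{r-1}$ which contains $\bar a$ exactly $m$ times has
  frequencies congruent to $-2m$. For $1\le m\le r-1$ its mean is zero.
  So the last integral is the same for the two choices of $A$, and the
  claim is proved.

  Now take $A=a+\bar a$. Since $g_{2\pi}$ is the identity, the
  variational equation shows that the time $2\pi$ map of (\ref{eq:ode})
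  is
  $$
  h+\epsilon^r\int_0^{2\pi}g_\theta^*(b+\bar b)\,d\theta+O(\epsilon^{2r}).
  $$
  Here $g_\theta$ is real, so the integral is twice the real part of
  (\ref{eq:complex}). It remains to use $J(\phi)=2rF(h+i\delta)$.
\end{proof}

\begin{theorem-proof}{Theorems~\ref{thr:main} and~\ref{thr:melnikov}}
  Take the product of the denominators of $\omega$ and $\eta$, evaluate
  it at $z=\phi(\theta)$, and let $D$ be the square of its modulus. Then
  the right hand side of (\ref{eq:ode}) is
  $(\epsilon P_1+\epsilon^rP_2)/D$, where $P_1$, $P_2$, $D$ are real
  polynomials in $\cos\theta$, $\sin\theta$, $h$ of degree $O(s^6)$.
  They depend continuously on $\delta$, and $D>0$ for $h=\delta=0$.

  Substitute
  $$
  h=x^2+y^2-1,\qquad e^{i\theta}=\frac{(x+iy)^2}{x^2+y^2},
  $$
  and multiply $P_1$, $P_2$, $D$ by a common power of $x^2+y^2$ so that
  they become polynomials in $x,y$. The field
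  $$
  X_{\epsilon,\delta}=(x^2+y^2)D\,(-y\partial_x+x\partial_y)
  +(\epsilon P_1+\epsilon^rP_2)(x\partial_x+y\partial_y)
  $$
  has degree $O(s^6)$, and its coefficients are continuous in
  $(\epsilon,\delta)$. The field $X_0=X_{0,0}$ has the form required in
  Theorem~\ref{thr:main}. Near the unit circle the trajectories of
  $X_{\epsilon,\delta}$ satisfy (\ref{eq:ode}). As $\theta$ is twice the
  polar angle, the return map is the second iterate of the map in
  Proposition~\ref{pr:return}, that is
  \begin{equation}\label{eq:final}
    h\mapsto h+8r\,\epsilon^{2r-1}\re F(h+i\delta)+O(\epsilon^{2r}).
  \end{equation}

  For a large $n$ choose $s$ of order $n^{1/6}$ so that the degree is at
  most $n$. Multiplying $F$ by a constant, we can assume that
  $F(h)=h^m(1+O(h))$, where $m\ge s^{r/5000}\ge cn^{r/30000}$. Setting
  $\delta=0$ in (\ref{eq:final}) proves Theorem~\ref{thr:melnikov}.

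  Now let $\delta>0$ and put $h=\delta t$. As $\delta\to0$,
  $$
  \delta^{-m}\re F(\delta t+i\delta)\to\re(t+i)^m
  $$
  uniformly for bounded $t$. The limit has $m$ simple real zeros, since
  the argument of $t+i$ runs monotonically through $(0,\pi)$. So for
  every small $\delta$ the function $\re F(h+i\delta)$ changes sign at
  least $m$ times on an interval which shrinks to $0$ with $\delta$. For
  this $\delta$ and all small $\epsilon>0$ the displacement of the map
  (\ref{eq:final}) has the same sign changes. It is analytic, so its
  zeros are isolated, and $X_{\epsilon,\delta}$ has at least $m$ limit
  cycles.

  When $\delta$ and $\epsilon$ tend to zero, these fields tend to $X_0$
  and the cycles tend to the unit circle. Thus $C(n)\ge cn^{r/30000}$
  for all large $n$. Taking $r>30000A$ we obtain
  Theorem~\ref{thr:main}.
\end{theorem-proof}

\end{document}
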